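\documentclass[a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MString}{\mathrm{MString}}
\newcommand{\BString}{\mathrm{BString}}
\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\MUsix}{\mathrm{MU}\langle 6\rangle}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\tmf}{\mathrm{tmf}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tors}{Tors}

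\title{An interpolation for string bordism, and the odd torsion of $\MString$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The odd torsion in the string bordism ring is $3$-primary, and Hovey and Ravenel showed in 1995 that it has exponent $3$. We determine this torsion in every dimension. It is a free module over a polynomial $\F_3$-algebra with generators in degrees $72,72,108,144,180,\dots$, on eight classes which are familiar from topological modular forms. This gives all string bordism groups away from the prime $2$. The method is an interpolation between $\MString$ and a complex oriented spectrum, modelled on the one between special and general linear cobordism. We also compute the $3$-torsion in the homotopy of $\MUsix$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Some history of bordism computations}
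By the end of the 1960s the unoriented, oriented, unitary, special unitary and spin bordism groups were all known. The last two were found by Conner and Floyd \cite{CF} and by Anderson, Brown and Peterson \cite{ABP}. The torsion in special unitary bordism is governed by the equivalence
\begin{equation}\label{CFeq}
\mathrm{MSU}\wedge\Sigma^{-2}\CP^\infty\simeq \mathrm{MU}.
\end{equation}
Nandy \cite{Nandy} proved the corresponding interpolation between the motivic spectra $\mathrm{MSL}$ and $\mathrm{MGL}$, and used it to transport information from $\mathrm{MGL}$ back to $\mathrm{MSL}$. The principle is to smash a theory which is not complex orientable with a complex whose consecutive cells are attached by multiples of a Hopf map. A homology computation identifies the result, and the cells then lead back to the original theory. We apply this principle to string bordism.

\subsection*{Some context on string bordism}
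The string bordism groups $\Omega^{\mathrm{String}}_n$ are the homotopy groups of the Thom spectrum $\MString=\mathrm{MO}\langle 8\rangle$. Giambalvo \cite{Gia71} computed them in low dimensions and showed that they have no $p$-torsion for $p>3$. Hovey \cite{Hovey} described the ring structure at those primes.

The main results at the prime $3$ are due to Hovey and Ravenel \cite{HR}. They proved that $\MString$ becomes a wedge of suspensions of $\BP$ after smashing with a three-cell complex, that the torsion is killed by $3$, and that the Adams--Novikov spectral sequence has only two differentials. Devalapurkar \cite{Dev} proved the claim of Hopkins and Mahowald that $\pi_*\MString\to\pi_*\tmf$ is onto, which bounds the torsion from below. Lorman, McTague and Ravenel \cite{LMR} have announced an approach through Hopf rings and the Adams spectral sequence. It aims at an analogue of Pengelley's splitting of $\mathrm{MSU}$ \cite{Pen}, and is described as ongoing in \cite{Tokic}. To our knowledge, the $3$-primary groups have so far been determined only in a finite range.

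\subsection*{What exactly is proved here}
Let $p(m)$ be the number of partitions of $m$, and put
\[
d(m)=p(m)-p(m-1)+\dots+(-1)^m p(0).
\]
This sequence begins $1,0,2,1,4,3,8,7,15$.

\begin{theorem}\label{mainintro}(Theorem \ref{main})
The odd torsion subgroup of $\Omega^{\mathrm{String}}_n$ is $(\Z/3)^{d(m)}$ if
\[
n=36m+e,\qquad m\geq 0,\qquad e\in\{3,10,13,20,27,30,37,40\},
\]
and it is zero for all other $n$.
\end{theorem}

The rank of $\Omega^{\mathrm{String}}_n$ is $p(i)-p(i-1)$ for $n=4i$, and zero otherwise. So the theorem determines every group $\Omega^{\mathrm{String}}_n[1/2]$. The argument, localized at $3$, runs as follows.
\begin{itemize}
\item The role of $\Sigma^{-2}\CP^\infty$ in \eqref{CFeq} is played by Ravenel's spectrum $T=T(1)$, which has one cell in each dimension $4i$. The additive group acts on the torsion-free ring $R=\pi_*(T\wedge\MString)$, and $H^*(\Ga;R)$ is the Adams--Novikov $E_2$-term of $\MString$ (Proposition \ref{interpolation}).
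\item The action gives a derivation $D$ of $R/3$ with $D^3=0$. The central step is to find its Jordan blocks (Theorem \ref{pure}). In homology there are infinitely many blocks of length two, coming from $K(\Z,3)$. A congruence between characteristic numbers shows that they combine with the generators $v_j$ of $\BP_*$ into blocks of length three. One relation in degree $24$ is left over, and we treat it with a Koszul complex.
\item From the Jordan blocks we obtain the whole $E_2$-term in positive filtration (Theorem \ref{Etwo}). Two relations in the stable stems then force all differentials, as they do for $\tmf$ \cite{Bauer}.
\end{itemize}
We record two consequences.

\begin{corollary}(Corollary \ref{tmf})
The first odd torsion class in the kernel of $\pi_*\MString\to\pi_*\tmf$ has dimension $75$.
\end{corollary}

\begin{corollary}(Corollary \ref{musix})
The $3$-torsion of $\pi_*\MUsix$ is additively the tensor product of the $3$-torsion of $\pi_*\MString$ with a polynomial $\F_3$-algebra on generators of degrees $18,54,90,\dots$.
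\end{corollary}

We do not construct a splitting of the spectrum $\MString$, and we say nothing about the prime $2$.

\medskip
\noindent\textbf{Outline of the paper.}
Section \ref{prelim} collects some algebra and describes the homology of $\BString$. Section \ref{interp} sets up the interpolation and determines the Jordan blocks. The bordism groups are computed in Section \ref{apps}.

\section{Notations and Preliminaries}\label{prelim}

\subsection{Notations}
All spaces and spectra are localized at $3$. Homology has coefficients in $k=\F_3$ unless others are shown. The \emph{weight} of an element is half of its internal degree. Graded objects are bounded below and of finite type, and $\chi(V)$ is the Poincar\'e series of $V$, in a variable $q$.

\begin{center}
\begin{tabular}{|c|l|}
\hline
$M$, $H$, $N$ & $\MString$, $H_*(M)$, and $\BP_*(M)$\\
$v_j$, $\ell_j$, $t_j$ & Hazewinkel generators of $\BP_*$, and the usual generators of\\
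 & $H_*(\BP;\Z_{(3)})$ and $\BP_*\BP$, all of weight $3^j-1$\\
$I$ & the ideal $(v_0,v_1,v_2,\dots)$ of $\BP_*$, where $v_0=3$\\
$\alpha$, $\beta$ & the classes $\alpha_1$ and $\beta_1$ in the stable stems $3$ and $10$\\
$H^*(\mathcal H;X)$ & cohomology of a comodule $X$ over a Hopf algebra $\mathcal H$\\
$H^*(\Ga;X)$ & the case $\mathcal H=\Z_{(3)}[t]$, with $t$ primitive of weight $2$\\
$J$ & the set $\{3^i+3^j : 0\leq i\leq j\}$\\
\hline
\end{tabular}
\end{center}

We use the following theorem of Milnor and Moore several times.

\begin{lemma}\label{MM}\cite[Theorem 4.7]{MM}, \cite[Theorem A1.1.17]{Rav}
Let $\mathcal H$ be a connected commutative Hopf algebra over $k$, and $X$ a connected commutative comodule algebra with subalgebra of primitives $X^{\mathcal H}$. Suppose that the map $X\to\mathcal H$, given by the coaction followed by the augmentation of $X$, is onto. Then $X\cong\mathcal H\otimes X^{\mathcal H}$ as a comodule and as an $X^{\mathcal H}$-module, and $X/X^{\mathcal H}_{>0}X\cong\mathcal H$.
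\end{lemma}

In particular, if $\mathcal H$ is polynomial, then $X$ is polynomial over $X^{\mathcal H}$ on any lifts of the generators of $\mathcal H$.

\subsection{Modules over $k[D]/D^3$}
A \emph{$D$-module} is a graded $k$-vector space, concentrated in even weights, with an operator $D$ of weight $-2$ such that $D^3=0$. Equivalently, it is a comodule over $k[t]/t^3$. The operator acts on tensor products by the Leibniz rule. A \emph{$D$-algebra} is a commutative algebra in $D$-modules.

A $D$-module is a sum of Jordan blocks of lengths one, two and three. We call the blocks of length one \emph{trivial} and those of length three \emph{free}. Free modules are projective and injective, and the tensor product of a free module with any module is free. For even $n$ put
\[
h_n(V)=(\ker D/\im D^2)_n,\qquad h_{n-1}(V)=(\ker D^2/\im D)_n,
\]
where the subscripts on the right are weights. We call the subscript of $h$ the \emph{Tate degree}. These groups are the homology of a complex, exact as a functor of $V$, whose differential has Tate degree $-3$. For a bounded chain complex of $D$-modules we define $h_*$ by totalization, with homological degree $i$ contributing $3i$ to the Tate degree.

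If $s>0$ and $s\equiv n \pmod 2$, then $h_n(V)$ is the part of $H^s(k[t]/t^3;V)$ of weight $n+3s$. Thus $h_*$ is Tate cohomology, with the periodicity class in $H^2$ set equal to $1$. In particular it has graded commutative products, and a filtered algebra gives a multiplicative spectral sequence. We have $h_*(k)=\Lambda[\alpha]$, with $\alpha$ in Tate degree $-1$. A trivial block of weight $n$ contributes a free $\Lambda[\alpha]$-module on a class of Tate degree $n$. A block of length two with top weight $n$ contributes one on a class of Tate degree $n-1$. The latter block is the quotient of a free block by a trivial one, so there is a K\"unneth isomorphism
\[
h_*(V)\otimes_{\Lambda[\alpha]}h_*(V')\cong h_*(V\otimes V').
\]

\begin{definition}
A $D$-module $V$ is \emph{pure} if it is a sum of free blocks and of trivial blocks in weights divisible by $6$. Equivalently, $h_n(V)=0$ unless $n\equiv 0,-1\pmod 6$. In that case we put $\Phi(V)=\ker D/\im D^2$, so that $h_*(V)=\Lambda[\alpha]\otimes\Phi(V)$.
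\end{definition}

\begin{lemma}\label{filtered}
Let $V$ have a filtration by submodules which is finite in each weight. If $\gr V$ is pure, then $V$ is pure and $\gr\Phi(V)=\Phi(\gr V)$.
\end{lemma}
\begin{proof}
The differentials in the spectral sequence $h_*(\gr V)\Rightarrow h_*(V)$ have Tate degree $-3$, so they vanish.
\end{proof}

\begin{lemma}\label{symfree}
Let $D$ be the derivation of $k[x,y,z]$ with $Dx=y$, $Dy=z$ and $Dz=0$. The submodule $W=k[y,z]\{1,x,x^2\}$ is the sum of $k\cdot 1$ and a free module. Hence $k[x,y,z]=k[x^3]\otimes W$ is the sum of $k[x^3]$ and a free module.
\end{lemma}
\begin{proof}
The submodule $W_0=k[z]\{1,x,y\}$ is the sum of $k\cdot 1$ and the free blocks $z^i\{x,y,z\}$. Filter $W/W_0$ by powers of $z$. The associated graded is the sum of the free blocks $z^iy^j\{x^2,xy,y^2\}$, so $W/W_0$ is free.
\end{proof}

\subsection{The homology of $\BString$}
This homology is known \cite{Gia69,HR}. We derive it in coordinates adapted to the Steenrod operation $P^1$. On homology, $D$ denotes the dual of $P^1$. For even $n$, let $s_n=\sum x_i^n\in H^{2n}(\BSpin;\Z_{(3)})$, where the $x_i^2$ are the Pontryagin roots. This class is primitive, and modulo $3$ it is indecomposable when $3\nmid n$.

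\begin{lemma}\label{cohomology}
Put $S^\vee=H^*(\BSpin)/(s_{1+3^j}:j\geq 0)$. As a Hopf algebra,
\[
H^*(\BString)=k[u_1,u_2,\dots]\otimes S^\vee ,
\]
where $u_j$ is primitive of weight $3^j+1$. Moreover $P^1u_{j+1}=u_j^3$ and $P^1u_1\neq 0$.
\end{lemma}
\begin{proof}
Use the Serre spectral sequence of $K(\Z,3)\to\BString\to\BSpin$. The fibre has cohomology
\[
\Lambda[\iota_0,\iota_1,\dots]\otimes k[Q_0\iota_1,Q_0\iota_2,\dots],
\]
where $\iota_{j+1}=P^{3^j}\iota_j$ and $Q_0$ is the Bockstein. Since $P^{3^j}s_{1+3^j}=\pm s_{1+3^{j+1}}$, the class $\iota_j$ transgresses to $\pm s_{1+3^j}$, and $Q_0\iota_j$ transgresses to zero. The $s_{1+3^j}$ form a regular sequence. So $H^*(\BString)$ is polynomial over $S^\vee$ on any lifts of the $Q_0\iota_j$.

Let $u_1$ be the lift of $Q_0\iota_1$. It is the bottom class, hence primitive. Put $u_{j+1}=P^{3^j}u_j$. The Adem relation $P^{3i}Q_0P^i=Q_0P^{3i}P^i$ shows that $u_j$ lifts $Q_0\iota_j$. The relation $P^1P^{3^j}=P^{3^j+1}$ gives $P^1u_{j+1}=u_j^3$. Finally, $\BString\to K(\Z,8)$ is $12$-connected at the prime $3$. It is therefore injective on $H^{12}$, and $P^1u_1\neq0$.
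\end{proof}

Since $s_2$ vanishes on $\BString$, the Thom isomorphism commutes with $P^1$. So as an algebra
\[
H=\Gamma\otimes S .
\]
Here $\Gamma$ is the divided power algebra on classes $y_j$ dual to the $u_j$, and $S\subset H_*(\BSpin)$ is the dual of $S^\vee$.

Write $H_*(\BSpin)=k[f_2,f_4,\dots]$, where $f_n$ is the image of the generator of $H_{2n}(\CP^\infty)$. The series $f=1+\sum f_nx^n$ satisfies $Df=x^3f'$. Let $\mathrm{AH}(z)=\exp(\sum_i z^{3^i}/3^i)$ be the Artin--Hasse series. Define elements $w_n$ and $a_n$ of even weight $n$ by
\[
f=\prod_n \mathrm{AH}(w_nx^n),\qquad xf'/f=\sum_n a_nx^n .
\]
The $w_n$ are again polynomial generators. Logarithmic differentiation gives
\begin{equation}\label{aformulas}
a_n=nw_n\quad(3\nmid n),\qquad a_{3n}=a_n^3,\qquad Da_n=na_{n-2}.
\end{equation}

\begin{lemma}\label{Sring}
We have $S=k[w_n:n\notin J]\otimes k[w_n^3:n\in J]$. If $n\notin J$, then $Dw_n\equiv a_{n-2}$ modulo decomposables of $S$.
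\end{lemma}
\begin{proof}
Write $df/f=\sum\omega_nx^n$, so that
\[
\omega_n=\sum_{3^i\mid n}w_{n/3^i}^{3^i-1}\,dw_{n/3^i}.
\]
Cap product with $s_n$ is the derivation $\theta_n$ with $\theta_nf=x^nf$. Thus the $\theta_n$ are dual to the basis $\omega_n$ of the K\"ahler differentials. As $\theta_{3n}=\theta_n^3$, the ring $S$ is the common kernel of the $\theta_n$ with $n\in J$. So $g\in S$ exactly when $dg$ lies in the span of the $\omega_n$ with $n\notin J$. Since $n\in J$ if and only if $3n\in J$, this is also the span of the $dw_n$ with $n\notin J$. That proves the first claim. The second follows from $\omega_n(D)=a_{n-2}$.
\end{proof}

We will need the quotients
\[
\bar\Gamma=\Gamma/(y_1),\qquad \bar S=S/(a_6,\ a_{3^j-1}:j\geq 2).
\]
The first is dual to $k[u_1^3,u_2,u_3,\dots]$, which is stable under $P^1$. The ideal defining the second is stable under $D$ by \eqref{aformulas}. Hence both are $D$-algebras, and $H\to\bar\Gamma\otimes\bar S$ is a map of $D$-algebras.

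\section{An interpolation between string bordism and Brown--Peterson theory}\label{interp}

\subsection{Main Question}
Let $T=T(1)$ be Ravenel's spectrum with $\BP_*T=\BP_*[t_1]\subset\BP_*\BP$, and let $\Sigma=\BP_*\BP/(t_1)$. We omit the first variable $\BP_*$ from Ext groups. There is a change of rings isomorphism \cite[Sections 6.5 and 7.1]{Rav}
\[
\Ext_{\BP_*\BP}(\BP_*[t_1]\otimes_{\BP_*} N)\cong\Ext_\Sigma(N),
\]
induced by $t_1\mapsto 0$. Let $R=\Ext^0_\Sigma(N)\subset N$, filtered by the subgroups $R\cap I^nN$. The ring $N$ is free over $\BP_*$ and concentrated in even weights, so $R$ is torsion-free and concentrated in even weights.

\begin{proposition}\label{interpolation}
\begin{enumerate}
\item We have $\Ext^s_\Sigma(N)=0$ for $s>0$. Hence $R=\pi_*(T\wedge M)$.
\item The inclusion $\gr R\subset\gr N=k[v_0,v_1,\dots]\otimes H$ induces a ring isomorphism
\begin{equation}\label{grR}
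\gr R\cong k[v_0,v_1,\dots]\otimes\Gamma\otimes S/(a_{3^j-1}:j\geq 2).
\end{equation}
\item The coaction $\psi$ on $N$ takes $R$ into $\Z_{(3)}[t_1]\otimes R$. For the resulting action of $\Ga$, there is a ring isomorphism $\Ext_{\BP_*\BP}(N)\cong H^*(\Ga;R)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Filter the cobar complex of $N$ over $\Sigma$ by powers of $I$. The associated graded is the cobar complex of $\gr N$ over $\mathcal P'=\mathcal P/(t_1)$, where $\mathcal P=k[t_1,t_2,\dots]$ is dual to the algebra of reduced powers. The map $H\to\mathcal P$ given by the Thom class factors through $H_*(\mathrm{MSpin})$. There it sends $xf$ to $\sum_j\xi_jx^{3^j}$, where Milnor's generator $\xi_j$ is the conjugate of $t_j$. So $a_6\mapsto\pm t_1^3$, and $a_{3^j-1}\mapsto\pm t_j$ modulo decomposables for $j\geq2$.

Lemma \ref{MM} now applies to $\gr N$, graded by weight plus filtration. It shows that $\gr N$ is cofree over $\mathcal P'$, and polynomial over its primitives on the $a_{3^j-1}$ with $j\geq2$. In each bidegree the cobar complex is finitely generated over $\Z_{(3)}$, and the filtration defines the $3$-adic topology. This gives (1) and (2).

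Write $\BP_*(T\wedge M)=N[\tau]$, with $\psi(\tau)=t_1\otimes1+1\otimes\tau$. Translation of $\tau$ is an action of $\Ga$ which commutes with $\psi$, so it preserves the primitives. A primitive therefore has the form $\sum(-\tau)^ir_i$ with all $r_i\in R$, and primitivity gives $\psi(r_0)=\sum t_1^i\otimes r_i$. Every $r_0\in R$ occurs, by the change of rings. The $\Ga$-cobar complex of $N[\tau]$ is a multiplicative resolution of $N$ by sums of shifted copies of $N[\tau]$. These have no higher Ext by (1), and their primitives form the $\Ga$-cobar complex of $R$. This proves (3).
\end{proof}

\begin{remark}
The proof shows that $H_*(T\wedge M)$ is cofree over $\mathcal P$, so $T\wedge M$ is a wedge of suspensions of $\BP$ \cite{BP}. This is our replacement for \eqref{CFeq}. The splitting of Hovey and Ravenel \cite[Corollary 2.2]{HR} uses only the $8$-skeleton of $T$. With all of $T$ we get a ring with a group action.
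\end{remark}

Let $D\colon N\to N$ extract the coefficient of $t=\pm t_1$ in $\psi$. We choose the sign so that $D$ induces the dual of $P^1$ on $H=N/IN$. It is a derivation preserving the powers of $I$. We have $Dv_1=\pm3$, and $Dv_j\in I^2$ for $j\geq2$ for reasons of weight. On $R$ we have $\psi=\exp(tD)$, so
\[
A=R/3
\]
is a $D$-algebra.

In weights below $8$ we have $R=N$. Since $a_6\mapsto\pm t_1^3$, a unit multiple $b_6\in R$ of a lift of $a_6$ satisfies
\begin{equation}\label{cubic}
\psi(b_6)=t^3+b_2t^2+b_4t+b_6
\end{equation}
for some $b_2,b_4\in R$. This is the Weierstrass cubic which also underlies the computation of $\pi_*\tmf$ in \cite{Bauer}. We have $Db_6=b_4$, $Db_4=2b_2$ and $Db_2=3$. So $b_2$ is a unit multiple of $v_1$. Since $P^1u_1\neq0$, the image of $b_4$ in $H$ is $\pm y_1$.

\textbf{The goal of this section is to find the Jordan blocks of $A$.}

\begin{theorem}\label{pure}
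The $D$-algebra $A$ is pure. The element $b_6^3$ is not a zero divisor in $\Phi(A)$, and $\Phi(A)/(b_6^3)$ is a polynomial algebra with one generator in each weight $18i$, $i\geq2$.
\end{theorem}

\subsection{Computing the Jordan blocks of $\bar\Gamma$ and $\bar S$}

\begin{lemma}\label{Gammabar}
We have $h_*(\bar\Gamma)=\Lambda[\alpha]\otimes\Lambda[\epsilon_2,\epsilon_3,\dots]$. Here $\epsilon_j$ is the class of odd Tate degree represented by $\gamma_3(y_{j-1})$.
\end{lemma}
\begin{proof}
On $k[u_1^3,u_2,\dots]$ we have $P^1=\sum_{j\geq2} u_{j-1}^3\,\partial/\partial u_j$. Dually, for $j\geq2$,
\[
D\gamma_{3i}(y_{j-1})=y_j\,\gamma_{3i-3}(y_{j-1}),\qquad Dy_j=0 .
\]
So $\bar\Gamma$ is the tensor product of $D$-subalgebras $\Gamma_j$, $j\geq2$, where $\Gamma_j$ has the basis $y_j^e\gamma_{3i}(y_{j-1})$ with $0\leq e\leq2$ and $i\geq0$. The operator $D$ preserves $i+e$. The summand with $i+e=0$ is trivial, the one with $i+e=1$ is a block of length two, and all the others are free. The class $\epsilon_j$ has square zero because its Tate degree is odd. Now apply the K\"unneth isomorphism.
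\end{proof}

\begin{lemma}\label{Sbar}
The $D$-algebra $\bar S$ is pure, and $\Phi(\bar S)=k[w_6^3,w_{12}^3,w_{18}^3,\dots]$.
\end{lemma}
\begin{proof}
For each positive multiple $m$ of $6$ we list the polynomial generators of $\bar S$ in weights $m$, $m-2$ and $m-4$, using Lemma \ref{Sring} and \eqref{aformulas}. There are none for $m=6$. The other cases are these.
\begin{center}
\begin{tabular}{|c|c|}
\hline
$m\notin J$ & $w_m,\ a_{m-2},\ a_{m-4}$\\
$m=3+3^j$, $j\geq2$ & $a_m$\\
$m\in 9J$ & $w_{m/3}^3,\ a_{m-2},\ a_{m-4}$\\
\hline
\end{tabular}
\end{center}
Let $\Pi$ be the subalgebra generated by the $a_n$ in the last two rows. For $m\in9J$ we have
\[
Da_{m-2}=a_{m-4},\qquad Da_{m-4}=-a_{m-6},\qquad Da_{m-6}=0 .
\]
Such an $m$ is either $9+3^j$ with $j\geq2$, or $3m'$ with $m'\in9J$. In the first case $a_{m-6}$ is a generator from the second row. In the second case $a_{m-6}=a_{m'-2}^3$. Hence multiplication is an isomorphism of $D$-modules
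\[
\bigotimes_{m\in9J}k[a_{m-4},a_{m-6}]\{1,a_{m-2},a_{m-2}^2\}\longrightarrow\Pi .
\]
By Lemma \ref{symfree}, $\Pi$ is the sum of $k$ and a free module.

Give $a_{m-2}$, $a_{m-4}$ and $a_{m-6}$ the auxiliary degree $m$, for $m\in9J$. This defines a grading of $\Pi$ which $D$ preserves. Give all other generators of $\bar S$ the auxiliary degree $1$. Let $F^r$ be spanned by the monomials of auxiliary degree at least $r$. Since $F^1$ is the augmentation ideal, $D$ preserves this filtration, and
\[
\gr\bar S=\Pi\otimes\Sym(F^1/F^2)
\]
as $D$-algebras. By Lemma \ref{Sring}, the module $F^1/F^2$ consists of the free blocks $\{w_m,a_{m-2},a_{m-4}\}$ for $m\notin J$, and the trivial blocks $w_{m'}^3$ for $m'\in3J$. The set $3J$ consists exactly of the multiples of $6$ in $J$. Lemma \ref{symfree} now shows that $\gr\bar S$ is pure, with $\Phi(\gr\bar S)$ polynomial on the $w_m^3$ for $6\mid m$. These cubes are killed by $D$ in $\bar S$, and Lemma \ref{filtered} finishes the proof.
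\end{proof}

\subsection{A closer look at the ring $R$}
The elements $b_2,b_4,b_6$ span a free block $V\subset A$. Let $K=A\otimes\Lambda V$ be the corresponding Koszul complex, a differential graded algebra in $D$-modules. Put
\[
\bar R=H_0(K)=R/(3,b_2,b_4,b_6),
\]
with the filtration induced from $R$.

\begin{lemma}\label{koszul}
\begin{enumerate}
\item As a $D$-algebra, $\gr\bar R=k[v_2,v_3,\dots]\otimes\bar\Gamma\otimes\bar S$, with $Dv_j=0$.
\item We have $H_i(K)=0$ for $i\geq2$, and $H_1(K)$ is a free $\bar R$-module on a class $\rho$ of weight $12$. This class is represented by a cycle
\[
(b_4^2-\lambda v)\otimes b_4+r\otimes b_2+r'\otimes b_6,
\]
where $\lambda\in k$, $r,r'\in A$, and $v\in A$ has positive filtration.
\end{enumerate}
\end{lemma}
\begin{proof}
The leading terms of $3,b_2,b_6$ are, up to sign, the polynomial generators $v_0,v_1,a_6$ in \eqref{grR}. So $b_2,b_6$ is a regular sequence in $A$, and $A'=A/(b_2,b_6)$ has
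\[
\gr A'=k[v_2,v_3,\dots]\otimes\Gamma\otimes\bar S .
\]
This ring is free over $k[v_2,y_1]/(y_1^3)$. Let $v\in A$ have leading term $v_2$. In weight $12$, the elements of $A'$ of positive filtration are the multiples of $vb_4$. Hence $b_4^3=\lambda vb_4$ in $A'$ for some $\lambda\in k$. Lifting a basis shows that $A'$ is free over $k[v,b_4]/(b_4^3-\lambda vb_4)$. For every value of $\lambda$, the annihilator of $b_4$ in this last ring is the free $k[v]$-module on $b_4^2-\lambda v$. This proves (2).

It also shows that $\bar R$ is free over $k[v]$ on the same basis. So the surjection $k[v_2,\dots]\otimes\bar\Gamma\otimes\bar S\to\gr\bar R$ is bijective, by a dimension count. It commutes with $D$ because both sides are quotients of the $D$-algebra $\gr R$, the left side through $\gr N$.
\end{proof}

The next lemma is the reason why the blocks of length two in $\bar\Gamma$ leave no trace in bordism.

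\begin{lemma}\label{key}
Let $j\geq2$ and $n=3^j-1$. The indecomposables of $A$ are one-dimensional in weights $n+2$ and $n$, and $D$ induces an isomorphism between them.
\end{lemma}
\begin{proof}
By \eqref{grR}, these two spaces are spanned by an element $z\in R$ with leading term $y_j$, and by an element with leading term $v_j$. It suffices to show that $Dz$ is indecomposable in $A$.

The Hurewicz map embeds $N$ in $\Z_{(3)}[\ell_1,\ell_2,\dots]\otimes H_*(M;\Z_{(3)})$. The formula $\eta_R(\ell_i)=\sum_a\ell_at_{i-a}^{3^a}$ shows that $D=\pm\partial/\partial\ell_1$, and that an element of $R$ has the form $r=r_0+\ell_1r_1+\ell_1^2r_2+\cdots$ with $r_i\in H_*(M;\Z_{(3)})$. For $r$ of weight $m$ put $\sigma_m(r)=\langle s_m,r_0\rangle$. This number vanishes on decomposables. It is divisible by $3$ on elements of positive filtration, so $\sigma_n(R)\subset3\Z_{(3)}$. It is therefore enough to prove that
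\begin{equation}\label{nine}
\sigma_n(Dz)\not\equiv0\pmod 9 .
\end{equation}

We first show that $\sigma_{n+2}(z)\not\equiv0\pmod9$. In weight $n+2$ the only generator of $H$ is $y_j$, so in this weight $H_*(\BString;\Z_{(3)})$ is spanned by $z_0$ and decomposables. If $9$ divided $\sigma_{n+2}(z)$, it would divide $s_{n+2}$ of every string bundle. The realification of $\prod_{i=1}^4(L_i-1)$ on $(\CP^\infty)^4$ has $s_2=0$, so it is a string bundle. In its class $s_{n+2}$ the monomial $x_1(x_2x_3x_4)^{3^{j-1}}$ has the coefficient
\[
(3^j+1)!\,/\,(3^{j-1}!)^3 ,
\]
whose $3$-adic valuation is $1$.

Next consider the orientation $M\to\mathrm{MSO}\to\BP$. It induces a $\BP_*$-algebra map $\phi\colon N\to\BP_*$. On $H_*(M;\Q)$ this map evaluates the class $\prod_i\exp_{\BP}(x_i)/x_i$. Work modulo $\ell_1^2$, $\ell_j^2$, and the $\ell_i$ with $i\neq1,j$. Then
\[
\exp_{\BP}(x)=x-\ell_1x^3-\ell_jx^{n+1}+(n+4)\ell_1\ell_jx^{n+3}.
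\]
Since $s_2=0$, it follows that
\[
\prod_i\exp_{\BP}(x_i)/x_i=1-\ell_js_n+(n+3)\ell_1\ell_js_{n+2}.
\]
So the coefficient of $\ell_1\ell_j$ in $\phi(z)$ is $(n+3)\sigma_{n+2}(z)\pm\sigma_n(Dz)$. Every element of $\BP_*$ of weight $n+2$ is decomposable, and every $v_i$ is divisible by $3$ in $\Z_{(3)}[\ell_1,\ell_2,\dots]$. Hence this coefficient is divisible by $9$. As $n+3$ is prime to $3$, we obtain \eqref{nine}.
\end{proof}

\subsection{The quotient $\bar R$ is pure}

\begin{proposition}\label{Rbar}
The map $\bar R\to\bar S$ induces an isomorphism on $h_*$.
\end{proposition}
\begin{proof}
For $j\geq2$ choose $z_j\in\bar R$ with leading term $\gamma_3(y_{j-1})$. Then $Dz_j$ has leading term $y_j$, and $D^2z_j$ has positive filtration. Let $v_j'\in\gr^1\bar R$ be the class of $D^2z_j$. The rings $A$ and $\bar R$ have the same indecomposables in weights above $6$, so $D^2z_j$ is indecomposable by Lemma \ref{key}. Elements of filtration at least $2$ are decomposable. Hence $v_j'\equiv\pm v_j$ modulo $(v_2,\dots,v_{j-1})$. Also $Dv_j'=0$. Thus
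\[
\gr\bar R=k[v_2',v_3',\dots]\otimes\bar\Gamma\otimes\bar S
\]
as $D$-algebras. By Lemma \ref{Gammabar}, the spectral sequence converging to $h_*(\bar R)$ has
\[
E_1=L\otimes h_*(\bar S),\qquad L=k[v_2',v_3',\dots]\otimes\Lambda[\epsilon_2,\epsilon_3,\dots].
\]
By construction $d_1\epsilon_j=\pm v_j'$. So $L$ is a differential subalgebra with homology $k$.

The algebra $L$ lies in nonnegative Tate degrees, and $d_1$ lowers the Tate degree. Hence the subspaces $L\otimes h_{\leq r}(\bar S)$ are subcomplexes, and their successive quotients are the complexes $L\otimes h_r(\bar S)$ with the differential of $L$. It follows that the map $E_1\to h_*(\bar S)$ induced by $\bar R\to\bar S$ is a quasi-isomorphism. Comparison with the spectral sequence of the trivially filtered ring $\bar S$ proves the claim.
\end{proof}

\subsection{The ring $A$ itself is pure}
Put $C'=\Phi(\bar R)\cong k[w_6^3,w_{12}^3,\dots]$. We compute $h_*(K)$ in two ways.

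First, filter $K$ by the exterior degree. The modules $\Lambda^1V$ and $\Lambda^2V$ are free, and $\Lambda^3V$ is trivial of weight $12$, hence of Tate degree $21$. This gives an exact sequence
\begin{equation}\label{firstLES}
\cdots\to h_{n-18}(A)\xrightarrow{\ \pm b_6^3\ }h_n(A)\to h_n(K)\to h_{n-21}(A)\to\cdots .
\end{equation}
The first map is $h_*(A)$-linear. It is identified by comparison with the algebra $\Sym V$, whose Koszul complex is a resolution of $k$ and for which $\Phi(\Sym V)=k[b_6^3]$.

Second, use the multiplicative spectral sequence $h_*(H_*K)\Rightarrow h_*(K)$. We have $D\rho=0$ for reasons of weight. By Lemma \ref{koszul}, the spectral sequence starts from $\Lambda[\alpha]\otimes C'\{1,\rho\}$, with $\rho$ in Tate degree $15$. Its only differential has the form $z\mapsto\partial(z)\rho$, where $\partial$ is a derivation of $C'$ of weight $-18$.

\begin{lemma}\label{partial}
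For $i\geq0$ let $\omega^{(i)}\in C'$ be the generator $w_{6\cdot3^i}^3$. Then $\partial^{3^i}\omega^{(i)}=\pm1$.
\end{lemma}
\begin{proof}
Put $c=P^1u_1$ and $c'=P^1c$. Both are primitive and lie in $S^\vee$. They are nonzero by Lemma \ref{cohomology} and the formula $Da_8=-a_6$. So they are the first two polynomial generators of $S^\vee$, and $k[u_1,c,c']$ is a polynomial Hopf subalgebra of $H^*(\BString)$ which is stable under $P^1$.

Its dual $\Theta$ is the divided power algebra on a free block $V'=\{e_4,e_6,e_8\}$. The map of $D$-algebras $A\to H\to\Theta$ sends $b_2,b_4,b_6$ to $0,\pm e_4,\pm e_6$. It therefore extends to a map from $K$ to the Koszul complex $K'=\Theta\otimes\Lambda V'$. We have
\[
H_*(K')=\bar\Theta\otimes\Lambda[\rho_4,\rho_6,\rho_8],\qquad \rho_m=e_m^2\otimes e_m ,
\]
where $\bar\Theta=\Theta/(V')$ is dual to $k[u_1^3,c^3,c'^3]$. The operator $D$ is zero on $H_*(K')$, because all weights are divisible by $6$. The cycle of Lemma \ref{koszul} maps to $\pm e_4^2\otimes e_4$ plus a multiple of $e_6\otimes e_6$. That multiple is zero since $e_6^2\neq0$. Hence $\rho\mapsto\pm\rho_4$.

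In the spectral sequence $h_*(H_*K')\Rightarrow h_*(K')$, let $\partial'\colon\bar\Theta\to\bar\Theta$ be the $\rho_4$-component of the differential from $H_0$ to $H_1$. Cap products with $u_1^3$, $c^3$ and $c'^3$ are derivations of $\Theta$ which kill $V'$ and commute with $D$. So they act on $K'$ and commute with $\partial'$. The dual of $\partial'$ is then a module endomorphism of $k[u_1^3,c^3,c'^3]$ of weight $18$. Thus $\partial'$ is the cap product with $\mu c^3$ for some $\mu\in k$.

Suppose that $\mu=0$. The only class of Tate degree $15$ in this spectral sequence is $\rho_4$, up to a scalar. So $\gamma_3(e_6)$ would survive, and $h_{18}(K')\neq0$. On the other hand, the filtration by exterior degree gives an exact sequence
\[
h_{18}(\Theta)\to h_{18}(K')\to h_{-9}(\Theta)=0 .
\]
By Lemma \ref{symfree}, the dual of $\Theta$ is the sum of $k[u_1^3]$ and a free module. Since $u_1^3$ has weight $12$, we get $h_{18}(\Theta)=0$. This is a contradiction, so $\mu=\pm1$.

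By naturality, $\partial^rz=\pm\langle c^{3r},z\rangle$ for every $z\in C'$ of weight $18r$. For $r=3^i$ the class $c^{3r}$ is a nonzero primitive of $S^\vee$. It vanishes on decomposables, so the pairing can be computed in $\bar S$. It is nonzero on $w_{6\cdot3^i}^3$, which is the only generator of $S$ in this weight.
\end{proof}

\begin{lemma}\label{kernel}
The derivation $\partial$ is onto. Its kernel $C_0$ is a polynomial algebra with one generator in each weight $18i$, $i\geq2$.
\end{lemma}
\begin{proof}
Given $z\in C'$, choose $i$ with $\partial^{3^i}z=0$. As $\partial^{3^i}$ is a derivation, $\partial^{3^i}(z\,\omega^{(i)})=\pm z$. So $\partial$ is onto, and $\chi(C_0)=(1-q^{18})\chi(C')$.

The formula $z\mapsto\sum_r\gamma_r\otimes\partial^rz$ makes $C'$ a comodule algebra over the divided power algebra on one generator of weight $18$, with primitives $C_0$. By Lemma \ref{partial}, the element $\omega^{(i)}$ maps to $\pm\gamma_{3^i}$. So Lemma \ref{MM} applies, and $C'$ is generated by $C_0$ and the $\omega^{(i)}$. The polynomial generators of $C'$ other than the $\omega^{(i)}$ can therefore be chosen in $C_0$. Together with the cubes of the $\omega^{(i)}$, they generate a polynomial subalgebra of $C_0$ with Poincar\'e series $(1-q^{18})\chi(C')$. This subalgebra is all of $C_0$.
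\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
Lemma \ref{kernel} gives a ring isomorphism $h_*(K)=\Lambda[\alpha]\otimes C_0$. If $n\not\equiv0,-1\pmod6$, then \eqref{firstLES} shows that $h_{n-18}(A)\to h_n(A)$ is onto. By induction $h_n(A)=0$, so $A$ is pure. The maps $h_n(K)\to h_{n-21}(A)$ now vanish for reasons of degree. So \eqref{firstLES} shows that multiplication by $b_6^3$ is injective on $\Phi(A)$, with cokernel $C_0$.
\end{proof}

\section{Some applications}\label{apps}

\subsection{The Adams--Novikov $E_2$-term of $\MString$}
The classes $\alpha$ and $\beta$ are represented, up to sign, by the cocycles $t$ and $t\otimes t^2+t^2\otimes t$ \cite[Chapter 4]{Rav}. The second generates the weight $6$ part of $H^2(\Ga;\Z_{(3)})$, which is $\Z/3$. The following lemma is an algebraic form of the three-cell splitting of \cite{HR}.

\begin{lemma}\label{periodic}
Let $X$ be an $R$-module with a compatible action of $\Ga$. Multiplication by $\beta$ from $H^s(\Ga;X)$ to $H^{s+2}(\Ga;X)$ is onto for $s=0$ and bijective for $s>0$.
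\end{lemma}
\begin{proof}
Let $Y=\Z_{(3)}\{1,t,t^2\}\subset\Z_{(3)}[t]$, and let $F(t)$ be the cubic \eqref{cubic}. The element $F(-t)\in R[t]$ is invariant under the diagonal action. Division with remainder gives an equivariant decomposition
\[
X[t]=\bigoplus_{i\geq0}F(-t)^i\,(X\otimes Y).
\]
The left side has no higher cohomology, so neither has $X\otimes Y$. Differentiation gives an exact sequence $0\to\Z_{(3)}\to Y\to Y\to\Z_{(3)}\to0$, where we omit the shifts of weight. Its Yoneda class restricts to the periodicity class of $k[t]/t^3$, so it is $\pm\beta$. Tensoring the sequence with $X$ proves the lemma.
\end{proof}

\begin{theorem}\label{Etwo}
The Adams--Novikov $E_2$-term of $M$ satisfies
\[
\beta^{-1}E_2=\Lambda[\alpha]\otimes k[\beta^{\pm1}]\otimes B,\qquad B=k[\Delta,g_2,g_3,\dots].
\]
Here $\Delta$ and $g_i$ have filtration $0$ and internal degrees $24$ and $36i$. The map $E_2\to\beta^{-1}E_2$ is bijective in positive filtration and onto in filtration $0$.
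\end{theorem}
\begin{proof}
The last sentence is Lemma \ref{periodic}. For $X=R$ or $A$, let $\hat H_n(X)$ be the part of $H^s(\Ga;X)$ of weight $n+3s$, for any $s>0$ with $s\equiv n\pmod2$. Since $3\beta=0$, these groups are killed by $3$. So there are exact sequences
\begin{equation}\label{bockstein}
0\to\hat H_n(R)\to\hat H_n(A)\to\hat H_{n-3}(R)\to0 .
\end{equation}

Invert $\beta$ in the Cartan--Eilenberg spectral sequence of the extension $k[t^3]\to k[t]\to k[t]/t^3$. We get a multiplicative spectral sequence
\begin{equation}\label{CE}
H^r(k[t^3];h_*(A))\Rightarrow\hat H_*(A),
\end{equation}
whose differentials have Tate degree $-3$. It converges because the $r$-th column lies in Tate degrees at least $3r-1$.

By Theorem \ref{pure}, the weights of $\Phi(A)$ are divisible by $18$. So its coaction takes values in $k[t^9]\otimes\Phi(A)$, and \eqref{cubic} gives $\psi(b_6^3)=t^9+b_6^3$. Lemma \ref{MM} shows that $\Phi(A)$ is polynomial on $b_6^3$ over its primitives, which are therefore isomorphic to $C_0$. By change of rings, the left side of \eqref{CE} is
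\[
\Lambda[\alpha]\otimes H^*(k[t^3]/t^9;k)\otimes C_0=\Lambda[\zeta]\otimes G,\qquad G=\Lambda[\alpha]\otimes k[\Delta]\otimes C_0 .
\]
Here $\zeta$ and $\Delta$ have Tate degrees $3$ and $12$. The class $\zeta$ is a permanent cycle, since it is represented by the cocycle $t^3$.

Let $\kappa(q)$ be the sum of the Poincar\'e series of the images of all differentials, taken with respect to the Tate degree. Then
\[
\chi(\hat H_*(A))=(1+q^3)\bigl(\chi(G)-\kappa\bigr).
\]
By \eqref{bockstein}, we get $\chi(\hat H_*(R))=\chi(G)-\kappa$. This series has nonnegative coefficients, so $\kappa$ is supported in degrees $\equiv0,-1\pmod6$. A differential on an element of $G$ would land in a degree $\equiv3,2\pmod6$. Hence all differentials vanish on $G$, and the spectral sequence collapses.

It follows that $\hat H_*(R)$ is the part of $\hat H_*(A)$ in degrees $\equiv0,-1\pmod6$, with associated graded ring $G$. As $G$ is free graded commutative, $\hat H_*(R)\cong G$.
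\end{proof}

\subsection{Stable homotopy groups of $\MString$}
From here on we use degrees instead of weights. The differentials have the form $d_r\colon E_r^{s,t}\to E_r^{s+r,t+r-1}$. Put $\tilde E_r=\beta^{-1}E_r$. By induction on $r$, the map $E_r^{s,*}\to\tilde E_r^{s,*}$ is onto for $s\geq0$ and bijective for $s\geq r-1$. Thus the differentials of $E_r$ are determined by those of $\tilde E_r$ which start in nonnegative filtration.

In $\tilde E_2$ we have $t\equiv0\pmod{12}$ for even $s$, and $t\equiv4\pmod{12}$ for odd $s$. So a nonzero $d_r$ either goes from even to odd filtration and has $r\equiv5\pmod{12}$, or goes from odd to even filtration and has $r\equiv9\pmod{12}$. On $B$ we have $d_5=\alpha\beta^2\delta$ for a derivation $\delta$ of degree $-24$. Let $Z=\ker\delta$.

\begin{proposition}\label{differentials}
We have $d_5\Delta=\pm\alpha\beta^2$, $d_9(\alpha\Delta^2)=\pm\beta^5$ and $\tilde E_{10}=0$. The ring $B$ is free over $Z$ on $1,\Delta,\Delta^2$. The generators $g_i$ can be chosen so that $Z=k[\Delta^3,g_2,g_3,\dots]$.
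\end{proposition}
\begin{proof}
We use Toda's relations $\alpha\beta^3=0$ and $\beta^6=0$. They hold because the stable stems $33$ and $60$ have no $3$-torsion \cite[Appendix A3]{Rav}. So both classes must be hit in the spectral sequence of $M$.

For $\alpha\beta^3\in E_2^{7,40}$ the only possible source is $E_5^{2,36}=k\{\beta\Delta\}$. For $\beta^6\in E_2^{12,72}$ the only possible source is $E_9^{3,64}$, which is spanned by $\alpha\beta\Delta^2$. This gives the two differentials. The second one hits a unit of $\tilde E_9$, so $\tilde E_{10}=0$.

We have $\tilde E_9=k[\beta^{\pm1}]\otimes(Z\oplus\alpha\cdot B/\delta B)$, and $d_9$ vanishes on $Z$. Hence $d_9$ gives a $Z$-linear isomorphism $B/\delta B\to Z$ which takes $\Delta^2$ to $\pm1$.

Since $\delta\Delta=\pm1$, the elements $1,\Delta,\Delta^2$ are independent over $Z$. We show by induction on the degree that their span $B'$ contains every $x\in B$. By induction we can write $\delta x=z_0+z_1\Delta+z_2\Delta^2$ with $z_i\in Z$. The first two terms lie in $\delta B'$. Passing to $B/\delta B$ gives $z_2=0$. So $\delta x\in\delta B'$, and $x\in B'$.

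Finally, $Z/(\Delta^3)\to B/(\Delta)$ is now an isomorphism. So the $g_i$ can be changed by multiples of $\Delta$ to lie in $Z$, and the last claim follows.
\end{proof}

An element of $E_2^{0,*}$ survives exactly when its image in $B$ lies in $Z$. Choose classes $[\Delta^3]\in\pi_{72}M$ and $[g_i]\in\pi_{36i}M$ which lift the generators of $Z$. The class $\alpha\Delta$ also survives. Let $b\in\pi_{27}M$ be detected by it.

\begin{theorem}\label{main}
The torsion subgroup of $\pi_*\MString_{(3)}$ is a free module over $\F_3\bigl[[\Delta^3],[g_2],[g_3],\dots\bigr]$ on the following eight classes.
\begin{center}
\begin{tabular}{|c|cccccccc|}
\hline
class & $\alpha$ & $\beta$ & $\alpha\beta$ & $\beta^2$ & $b$ & $\beta^3$ & $b\beta$ & $\beta^4$\\
degree & $3$ & $10$ & $13$ & $20$ & $27$ & $30$ & $37$ & $40$\\
\hline
\end{tabular}
\end{center}
In particular Theorem \ref{mainintro} holds.
\end{theorem}
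\begin{proof}
Let $z\in Z$ be nonzero and $i\geq0$. By Proposition \ref{differentials}, the differential $d_5$ takes $\beta^i\Delta z$ and $\beta^i\Delta^2z$ to $\pm\alpha\beta^{i+2}z$ and $\pm\alpha\beta^{i+2}\Delta z$. The differential $d_9$ takes $\alpha\beta^i\Delta^2z$ to $\pm\beta^{i+5}z$. There are no later differentials. So
\[
E_\infty^{>0,*}=Z\{\alpha,\ \alpha\beta,\ \alpha\Delta,\ \alpha\beta\Delta,\ \beta,\ \beta^2,\ \beta^3,\ \beta^4\}.
\]
The group $E_\infty^{0,*}\subset R$ is torsion-free. Hence the torsion subgroup consists of the elements of positive filtration. The degrees in $Z$ are divisible by $36$, and the eight degrees in the table are distinct modulo $36$. So in each degree the torsion occupies a single filtration, and there are no extension problems.

Putting $x=q^{36}$, we have
\[
\chi(Z)=\frac1{1-x^2}\prod_{i\geq2}\frac1{1-x^i}=\frac1{1+x}\sum_mp(m)x^m=\sum_md(m)x^m .
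\]
String bordism has no $p$-torsion for $p>3$ \cite[Theorem 4.3]{Gia71}, so Theorem \ref{mainintro} follows.
\end{proof}

\begin{corollary}\label{tmf}
The map $\pi_n\MString\to\pi_n\tmf$ is bijective on $3$-torsion for $n<75$. For $n=75$ its kernel on $3$-torsion is $\Z/3$.
\end{corollary}
\begin{proof}
The $3$-torsion of $\pi_n\tmf$ is $\Z/3$ when $n$ is congruent modulo $72$ to one of the eight degrees above, and is zero otherwise. Moreover $\beta^4\neq0$ in $\tmf$ \cite{Bauer}. This settles the degrees $20$ and $40$. In the six other degrees of the table, and in degree $75$, both homotopy groups are finite, and the map is onto by \cite[Theorem 1.1]{Dev}. Now use $d(1)=0$ and $d(2)=2$.
\end{proof}

\subsection{Stable homotopy groups of $\MUsix$}

\begin{proposition}\label{modules}
Let $X$ be a connective spectrum of finite type with $H_*(X)$ concentrated in even degrees. Suppose that under the dual of $P^1$, the module $H_*(X)$ is the sum of a free module and a trivial module $U$ whose degrees are divisible by $6$. Then $\Tors M_*(X)\cong U\otimes\Tors\pi_*M$.
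\end{proposition}
\begin{proof}
A minimal cell structure on $X$ filters $\BP_*(M\wedge X)$ by suspensions of $N$. As in Proposition \ref{interpolation}, the $E_2$-term of $M\wedge X$ is therefore the $\Ga$-cohomology of a torsion-free $R$-module, and Lemma \ref{periodic} applies to it.

The cells also give a spectral sequence from $\tilde E_2\otimes H_*(X)$ to $\tilde E_2(M\wedge X)$. It converges since $t-6s$ is bounded below on $\tilde E_2$. Up to sign, its first differentials are $x\mapsto\alpha\,Dx$ and $\alpha x\mapsto\beta\,D^2x$, the latter because $\beta=\pm\langle\alpha,\alpha,\alpha\rangle$. They leave $\tilde E_2\otimes U$. There $t\equiv0\pmod6$ for even $s$ and $t\equiv4\pmod6$ for odd $s$, so no further differential is possible. Thus
\[
\tilde E_2(M\wedge X)=\Lambda[\alpha]\otimes k[\beta^{\pm1}]\otimes B_X,\qquad B_X\cong B\otimes U .
\]

By the same congruences, the only possible Adams--Novikov differentials before the tenth page are $d_5$ on even filtration, and $d_3$ and $d_9$ on odd filtration. We have $d_3=0$, as every class of odd filtration is a multiple of $\alpha$. The tenth page is a module over $\tilde E_{10}=0$, so it vanishes. The proof of Proposition \ref{differentials} now gives $B_X=Z_X\{1,\Delta,\Delta^2\}$, where $Z_X$ is the kernel of $d_5$ on $B_X$. Hence $\chi(Z_X)=\chi(Z)\chi(U)$.

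As in Theorem \ref{main}, the group $E_\infty^{>0,*}$ is the direct sum of the products of $Z_X$ with the eight classes. These products detect elements of order $3$, so there are no additive extensions.
\end{proof}

\begin{corollary}\label{musix}
The torsion subgroup of $\pi_*\MUsix_{(3)}$ is an $\F_3$-vector space with Poincar\'e series
\[
\frac{q^3+q^{10}+q^{13}+q^{20}+q^{27}+q^{30}+q^{37}+q^{40}}{(1-q^{72})\,\prod_{i\geq2}(1-q^{36i})\,\prod_{i\geq0}(1-q^{36i+18})}.
\]
\end{corollary}
\begin{proof}
At the prime $3$, complex conjugation gives splittings of infinite loop spaces $\mathrm{BSU}\simeq\BSpin\times W$ and $\mathrm{BU}\langle6\rangle\simeq\BString\times W$, with realification null on $W$. So $\MUsix\simeq M\wedge W_+$, and $H^*(W)=k[c_3,c_5,c_7,\dots]$.

By the Wu formula, $P^1c_n\equiv\pm(n+2)c_{n+2}$ modulo decomposables. The indecomposables therefore form the free blocks $\{c_{6i+3},c_{6i+5},c_{6i+7}\}$. Filter by powers of the augmentation ideal. By Lemma \ref{symfree}, the associated graded is the sum of a free module and $k[c_3^3,c_9^3,\dots]$. Dualize, and apply Lemma \ref{filtered} to the even weights and, after a shift by $9$, to the odd weights. Then Proposition \ref{modules} applies to $X=W_+$, with $\chi(U)=\prod_{i\geq0}(1-q^{36i+18})^{-1}$.
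\end{proof}

\end{document}
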